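\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\law}{law}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}
\title[Bounds for commuting transformations]{Local models for commuting
transformations and bounds in the multidimensional Szemer\'edi theorem}
\author{Claude}
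\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subset of $\{1,\dots,N\}^d$ of density $\delta$ contains a
homothetic copy of $\{0,\dots,k-1\}^d$ as soon as $N$ exceeds a tower of
exponentials in $k/\delta$ whose height depends only on $d$. Thus, for every
finite configuration in every dimension, the multidimensional Szemer\'edi
theorem holds with a bound given by a fixed number of iterated logarithms. The
proof uses no density increment. We describe the set locally by independent
random variables attached to affine subspaces, and we arrange this description
to be invariant in one direction. This lowers the dimension by one.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and context}
A \emph{copy} of a finite set $V\subset\Z^d$ is a set $b+rV$ with $b\in\Z^d$ and
$r\geq1$ an integer. Furstenberg and Katznelson~\cite{FK} deduced from their
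multiple recurrence theorem for commuting transformations that every dense subset
of a large cube contains a copy of $V$. Their proof does not say how large the
cube has to be.

In dimension one, Gowers~\cite{G1} showed that density $(\log\log N)^{-c}$
suffices; see~\cite{LSS} for an improvement. The norms that he introduced are
the finite counterparts of the seminorms of Host and Kra~\cite{HK}. After the
convergence theorem of Tao~\cite{T1} and its ergodic proof by Austin~\cite{A1},
Host~\cite{H} defined box seminorms and magic extensions, in order to make the
methods used for one transformation available for several. A basic test for such
methods is whether they give bounds of Gowers' type in the theorem of
Furstenberg and Katznelson.

The effective proofs by hypergraph regularity~\cite{G2,NRS,RS} give bounds whose
level in the Ackermann hierarchy grows with the size of $V$. Shelah~\cite{Sh}
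has recently announced a bound of Grzegorczyk class $\mathcal E^5$ in the
density Hales--Jewett theorem. This is far above any tower of fixed height. In
dimension at least two, much better bounds are known for special configurations:
the corner $\{(0,0),(1,0),(0,1)\}$, by Shkredov~\cite{Sk} and by Jaber, Liu,
Lovett, Ostuni and Sawhney~\cite{JLLOS}, and the L-shape over finite fields, by
Peluse~\cite{P2}. These proofs are density increment arguments.
Austin~\cite{A3} described the difficulty in extending them: one seems to need an
inverse theorem for box seminorms in linearly dependent directions.

\subsection{Results}
We write $[N]=\{1,\dots,N\}$, and $\exp^{(m)}$ for the $m$-fold iterate of the
exponential.

\begin{theorem}
\label{th:main}
For every $d\geq1$ there is an integer $m=m(d)$ with the following property. Let
$k\geq2$, $0<\delta\leq1$ and $N\geq\exp^{(m)}(k/\delta)$. Then every
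$A\subset[N]^d$ with $|A|\geq\delta N^d$ contains a copy of $\{0,\dots,k-1\}^d$.
\end{theorem}

So a subset of $[N]^d$ with no copy of a given finite set has density
$O(1/\log^{(m)}N)$. Taking $\delta=1/r$ gives a bound of the same type in
Gallai's theorem for $r$ colours. We also get a lower bound for the limit in
Tao's theorem.

\begin{corollary}
\label{cor:rec}
For every $d$ there is $m'$ such that, if $T_1,\dots,T_d$ are commuting measure
preserving transformations of a probability space $(X,\mu)$ and
$\mu(A)=\delta>0$, then
$$
\lim_{N\to+\infty}\frac1N\sum_{n=1}^N
\mu\bigl(A\cap T_1^{-n}A\cap\dots\cap T_d^{-n}A\bigr)\geq
\frac1{\exp^{(m')}(1/\delta)}\ .
$$
\end{corollary}

\begin{proof}
Write $a(n)$ for the summand. The limit exists by~\cite{T1}. Let $N_1$ be given
by Theorem~\ref{th:main} for $k=2$ and density $\delta/2$. For each $n$, the set
of $v\in[N_1]^d$ with $T_1^{nv_1}\cdots T_d^{nv_d}x\in A$ has density at least
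$\delta/2$ for a set of $x$ of measure at least $\delta/2$. Hence
$\delta/2\leq N_1^d\sum_{r\leq N_1}a(rn)$. Averaging over $n$ shows that the
limit is at least $\delta/(2N_1^{d+2})$.
\end{proof}

We have made no attempt to keep $m(d)$ small. The only deep external input is
Gowers' paper~\cite{G1}. We use its main theorem, and one of its intermediate
results, stated in Section~\ref{subsec:gowers}.

Several of our tools are adapted from earlier work. Lifting a configuration to
independent coordinates is the usual passage to hypergraphs~\cite{So}, and is
also the principle of the magic extension of~\cite{H}. Enlarging a system until
no extension brings new information is Austin's method~\cite{A1,A2}. We measure
information by entropy, as in~\cite{T2}, and we resample coordinates as in the
theory of exchangeable arrays~\cite{Al} and in the pinning lemma
of~\cite{M,RT}. Section~\ref{sec:local} uses the reducible functions of
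Walsh~\cite{W} and a degree lowering argument in the spirit of
Peluse~\cite{P1}. The main new step is the gluing of Section~\ref{sec:model},
which takes the place of an inverse theorem.

\subsection{Contents}
The dimension $d$ is fixed. We call a quantity \emph{elementary} in some
parameters if it is at most $\exp^{(m)}$ of their sum, with $m$ depending only
on $d$. Substituting elementary functions into one another a bounded number of
times gives an elementary function.

Let $d\geq2$ and $V=\{0,\dots,k-1\}^d$. Let $\CL$ be the finite set of linear
subspaces of $\Q^d$ spanned by subsets of $V-V$. Each proper $W\in\CL$ is
orthogonal to a non-zero integer vector with coordinates at most
$\Delta=d!\,k^d$ in absolute value. Therefore
$$
e=\bigl((2\Delta+1)^{d-1},\dots,2\Delta+1,1\bigr)
$$
belongs to no proper $W\in\CL$. For $p\in\Z^d$ put $\bar p=p-p_de$, viewed as a
point of $\Z^{d-1}=\Z^{d-1}\times\{0\}$. Given an integer $L$, the \emph{window}
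is
$$
P=\{b+ne\colon b\in[L]^{d-1},\ 0\leq n\leq L\}\ .
$$

Suppose that a probability space $\Omega_W$ is given for each $W\in\CL$, and let
$\Omega=\prod_W\Omega_W$. For each $W$ and each coset $c$ of $W$ meeting $\Z^d$,
draw a point $u_c\in\Omega_W$, all independently. For $p\in\Z^d$ write
$$
u^p=(u_{p+W}\colon W\in\CL)\in\Omega\ .
$$
Thus $u^p$ and $u^{p'}$ have the same $W$-coordinate if $p-p'\in W$, and
independent $W$-coordinates otherwise. Most of the paper is devoted to the
following statement.

\begin{theorem}
\label{th:model}
Let $\delta,\epsilon>0$, and let $N$ exceed a suitable elementary function of
$k,L,1/\delta,1/\epsilon$. Assume that $A\subset[-N,N]^d$ has density at least
$\delta$ and contains no copy of $V$. Then there exist probability spaces
$\Omega_W$ and functions $\varphi_b\colon\Omega\to[0,1]$, $b\in[L]^{d-1}$, such
that $\int\varphi_b\geq\delta/4$ for every $b$ and
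$$
\E\prod_{p\in V'}\varphi_{\bar p}(u^p)\leq\epsilon
\quad\text{for every copy $V'\subset P$ of $V$.}
$$
\end{theorem}

The point is that the function used at $p$ depends only on $\bar p$. The spaces
$\Omega_W$ may be very complicated, but the next inequality does not see this.
It is a form of the inequality of Erd\H os~\cite{E} for complete multipartite
hypergraphs.

\begin{proposition}
\label{prop:jensen}
Let $V'\subset\Z^d$ be finite and $g_p\colon\Omega\to[0,1]$, $p\in V'$. Then
$$
\E\prod_{p\in V'}g_p(u^p)\geq
\Bigl(\int_\Omega\prod_{p\in V'}g_p\Bigr)^{|V'|^{|\CL|}}\ .
$$
\end{proposition}

\begin{proof}
Fix $W$, and fix all the variables attached to the other subspaces. The
integrand has the form $\prod_cG_c(u_c)$, with at most $|V'|$ factors
$0\leq G_c\leq1$, and
$\prod_c\int G_c\geq(\int\prod_cG_c)^{|V'|}$. By Jensen's inequality, the
expectation is at least the $|V'|$-th power of the one obtained by replacing all
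the $u_c$ by a single variable. We do this for each $W$ in turn.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}, assuming Theorem~\ref{th:model}]
We use induction on $d$. The case $d=1$ is~\cite[Theorem~18.2]{G1}. Let
$d\geq2$. After replacing $\delta$ by $3^{-d}\delta$, we may regard $A$ as a
subset of $[-N,N]^d$. The set $\bar V$ contains $\{0,\dots,k-1\}^{d-1}$ and has
diameter polynomial in $k$. By the induction hypothesis there is $L$, elementary
in $k/\delta$, such that every subset of $[L]^{d-1}$ of density at least
$\delta/16$ contains a copy $b+r\bar V$. For such a copy we have
$b+rV\subset P$, and there are at most $L^d$ pairs $(b,r)$. Put
$$
c=(\delta/16)^{|V|+1}L^{-d}\quad\text{and}\quad
\epsilon=\tfrac12\,c^{|V|^{|\CL|}}\ .
$$
Then $1/\epsilon$ is elementary in $k/\delta$. Assume that $A$ contains no copy
of $V$, and apply Theorem~\ref{th:model}.

For a set of $u\in\Omega$ of measure at least $\delta/16$, the set
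$\{b\colon\varphi_b(u)\geq\delta/8\}$ has density at least $\delta/16$, and so
contains a copy of $\bar V$. Hence some copy $V'\subset P$ of $V$ satisfies
$\int\prod_{p\in V'}\varphi_{\bar p}\geq c$. By Proposition~\ref{prop:jensen},
$\E\prod_{p\in V'}\varphi_{\bar p}(u^p)\geq2\epsilon$, a contradiction.
\end{proof}

In Section~\ref{sec:atoms} we attach to $A$ a family of random variables and
establish a Markov property for them. Theorem~\ref{th:model} is proved in
Section~\ref{sec:model}. Both sections rely on Proposition~\ref{prop:local},
whose proof is postponed to Section~\ref{sec:local}.

\section{Atoms and stable schemes}
\label{sec:atoms}

\subsection{Notation}
A \emph{flat} is an affine subspace of $\Q^d$. The size $|\cdot|$ of a vector is
its sup norm. Distances between laws are in total variation, and entropies are
in base $2$. We use Pinsker's inequality and the following standard continuity
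property. If $Y$ takes values in $\{0,1\}^a$ and two laws of a pair $(Y,Z)$ are
within $\theta$, then the two values of $H(Y\mid Z)$ differ by
$O(a\sqrt\theta)$, whatever the range of $Z$. Moreover the conditional laws of
$Y$ given $Z$ differ by $O(\theta)$ on average.

\subsection{Atoms}
Let $R$ be a large integer and $Q=[-R,R]^d\cap\Z^d$. An \emph{atom} is a pair
$\alpha=(p,\iota)$, where $p\in Q$ and $\iota\colon Q\to\{0,\dots,R\}$ satisfies
$\iota(p)=0$. The values of $\iota$ are its \emph{indices}, and its
\emph{support} is
$$
S(\alpha)=\{p\}\cup\{q\colon\iota(q)\neq0\}\ .
$$
The \emph{flat} of $\alpha$ is the affine span of $S(\alpha)$. The
\emph{dimension} of $\alpha$ is that of its flat, and $\alpha$ is \emph{full} if
its dimension is $d$.

Let $f\colon\Z^d\to\{0,1\}$ and integers $M,M_1$ be given. Under the probability
$\PP$, the variable $x$ is uniform in $[M]^d$, the variables $y_{q,i}$
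($q\in Q$, $0\leq i\leq R$) are uniform in $[M_1]$, and all are independent. For
$\alpha=(p,\iota)$ define
$$
X_\alpha=f\Bigl(x+\sum_{q\in Q}y_{q,\iota(q)}\,(p-q)\Bigr)\ .
$$
For a set $\CA$ of atoms we write $X_\CA=(X_\alpha\colon\alpha\in\CA)$, and for
$S\subset Q$ we write $y_{S,i}=(y_{q,i}\colon q\in S)$. Note that
\begin{equation}
\label{eq:miss}
X_\alpha\text{ does not depend on }y_{S(\alpha),0}\ .
\end{equation}
We denote by $\E_0$ the conditional expectation given $x$ and $y_{Q,0}$.

Put $h=\sum_qy_{q,0}$, $x'=x-\sum_qy_{q,0}\,q$ and $t_{q,i}=y_{q,i}-y_{q,0}$. In
these coordinates,
\begin{equation}
\label{eq:coord}
X_\alpha=f\Bigl(x'+hp+\sum_{q\in S(\alpha)}t_{q,\iota(q)}\,(p-q)\Bigr)\ .
\end{equation}
The atoms of dimension $0$ are identified with the points of $Q$. For them,
$X_p=f(x'+hp)$, and $h\geq1$.

A \emph{displacement} $\sigma$ acts on atoms by translating $p$ and the argument
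of $\iota$ by a fixed vector, and permuting the non-zero indices. It is defined
on the atoms whose translated support lies in $Q$.

\begin{proposition}
\label{prop:local}
Let $\delta,\eta>0$, and let $N_0$ exceed a suitable elementary function of
$R,1/\delta,1/\eta$. If $A\subset[-N_0,N_0]^d$ has density at least $\delta$,
there exist $a\in\Z^d$ and $r,M,M_1\geq1$ such that, for $f(x)=\one_A(a+rx)$:
\begin{enumerate}
\item[(a)] $\PP(X_p=1)\geq\delta/3$ for every $p\in Q$.
\item[(b)] If a displacement $\sigma$ is defined on $\CA$, the laws of $X_\CA$
and $X_{\sigma\CA}$ are within $\eta$.
\item[(c)] If $\CA$ consists of at most $R$ full atoms then, for every $z$,
$$
\bigl\Vert\E_0\one_{\{X_\CA=z\}}-\PP(X_\CA=z)\bigr\Vert_{L^1(\PP)}\leq\eta\ .
$$
\end{enumerate}
\end{proposition}

Until the end of Section~\ref{sec:model}, $f$, $M$ and $M_1$ are given by this
proposition with $\eta=2^{-R^2}$. The integer $R$ is assumed to be much larger
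than all the sizes and indices that occur. This is legitimate because the bounds
obtained for them depend neither on $R$ nor on $f$.

\subsection{Schemes}
A probability $\mu=w\PP$ is \emph{admissible of complexity $n$} if
$0\leq w\leq n$ and $w$ is a function of at most $n$ variables $X_\alpha$, where
the atoms $\alpha$ are full, with supports in $[-n,n]^d$ and indices at most
$n$.

A \emph{scheme} is a pair $(\CA,\mu)$, where $\CA$ is a set of atoms and $\mu$
is admissible. It comes with a \emph{size}
$m=(m_0\leq m_1\leq\dots\leq m_{d+1})$, which is a vector of upper bounds:
\begin{itemize}
\item for $j\leq d$, the set $\CA$ has at most $m_j$ atoms of dimension
$\leq j$, and their supports lie in $[-m_j,m_j]^d$;
\item all the indices are at most $m_{d+1}$, and $\mu$ has complexity
$m_{d+1}$.
\end{itemize}
We always assume that $m_0$ exceeds a large constant depending on $d$. For an
increasing elementary function $E\geq2$, let $m^E$ be the vector with
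coordinates
$$
(m^E)_j=m_j^{E(m_{j-1})},\quad\text{where }m_{-1}=1\ .
$$
So each coordinate grows only polynomially in itself. A bounded number of
operations of this form is dominated by a single one.

For a flat $\ell$, let $\CA_\ell$ be the set of atoms of $\CA$ whose flat is
$\ell$. Let $\CA_{>\ell}$ be the set of those whose flat strictly contains
$\ell$, and $\CA_{\not\subset\ell}$ the set of those whose flat is not contained
in $\ell$.

\begin{definition}
Let $(\CA,\mu)$ be a scheme of size $m$. A scheme $(\CB,\nu)$ is an
\emph{extension} of it if $\CA\subset\CB$ and the laws of $X_\CA$ under $\mu$
and $\nu$ are within $m_{d+1}^{-12}$. The scheme $(\CA,\mu)$ is
\emph{$E$-stable} if, for every extension $(\CB,\nu)$ of size $m^E$ and every
flat $\ell$ of dimension $j<d$,
\begin{equation}
\label{eq:stable}
H_\nu(X_{\CA_\ell}\mid X_{\CB_{>\ell}})\geq
H_\mu(X_{\CA_\ell}\mid X_{\CA_{>\ell}})-m_j^{-3}\ .
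\end{equation}
\end{definition}

\begin{lemma}
\label{lem:stable}
For every elementary $E$ there is an elementary $E'$ with the following
property. For every scheme $(\CA,\mu)$ of size $m$ there is an $E$-stable scheme
$(\CA',\mu')$, of a size $m'$ with $m\leq m'\leq m^{E'}$, such that
$\CA\subset\CA'$ and the laws of $X_\CA$ under $\mu$ and $\mu'$ are within
$2m_{d+1}^{-12}$.
\end{lemma}

\begin{proof}
Suppose that~\eqref{eq:stable} fails for an extension $(\CB,\nu)$ and a flat of
dimension $j$. We add to $\CA$ the atoms of $\CB$ of dimension $>j$ and replace
$\mu$ by $\nu$. We replace $m_i$ by $(m^E)_i$ for $i>j$, and leave $m_i$
unchanged for $i\leq j$. Call this a \emph{step of level $j$}. We repeat it as
long as possible. Since $m_{d+1}$ at least doubles at each step, the total
change in the law of the original variables is as stated.

Consider the quantity
$$
\mathcal H_j=\sum_{\dim\ell=j}H_\mu(X_{\CA_\ell}\mid X_{\CA_{>\ell}})
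\in[0,m_j]\ .
$$
A step of level $\geq j$ leaves the atoms of dimension $j$ unchanged and
enlarges the conditioning. By continuity of entropy, it increases $\mathcal H_j$
by at most $O(m_{d+1}^{-5})$, and these errors have a sum less than $1$. A step
of level $j$ decreases $\mathcal H_j$ by at least $m_j^{-3}/2$. Hence a run of
steps of levels $\geq j$ contains at most $4m_j^4$ steps of level $j$. In
particular the process stops.

Let $m'$ be the final size. The number of steps of level $<i$ is at most
$$
n_i=\prod_{j<\min(i,d)}\bigl(4m_j'^{\,4}+1\bigr)\ ,
$$
and only these steps change the $i$-th coordinate of the size. Therefore
$m_0'=m_0$ and
$$
m'_i\leq m_i^{E(m'_{i-1})^{n_i}}\ .
$$
By induction on $i$, both $m'_{i-1}$ and $n_i$ are elementary in $m_{i-1}$, and
the result follows.
\end{proof}

\subsection{Resampling}
Conditionally independent copies of some of the variables can be adjoined
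without leaving the class of admissible measures, up to a small error.

\begin{lemma}
\label{lem:copies}
Let $\mu$ be admissible of complexity $n\geq2$, let
$S\subset[-n,n]^d\cap\Z^d$, $J\geq1$ and $0<\theta<1$. There is an admissible
measure $\mu'$, of complexity $(nJ/\theta)^{O(J)}$, with the following
properties. It coincides with $\mu$ on the \emph{old} variables, namely $x$ and
the $y_{q,i}$ with $i\leq n$. The joint law of the old variables and of
$y_{S,n+1},\dots,y_{S,n+J}$ is within $\theta$ of a law under which
$y_{S,0},y_{S,n+1},\dots,y_{S,n+J}$ are independent and identically distributed,
conditionally on the other old variables.
\end{lemma}

\begin{proof}
Write $\mu=w\PP$, and let $\bar w$ be the integral of $w$ in $y_{S,0}$. For
$i>n$, let $w_i$ be obtained from $w$ by substituting $y_{S,i}$ for $y_{S,0}$.
This substitution turns an atom with support $S'$ into an atom with support
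$S'\cup S$, so $w_i$ is a function of full atoms. The law that we want to
approximate has density $w\prod_{i=n+1}^{n+J}(w_i/\bar w)$.

Let $I=\lceil nJ^2/\theta^2\rceil$. For each $i\in\{n+1,\dots,n+J\}$ choose a
set of $I$ indices greater than $n$ and containing $i$, these sets being
disjoint. Let $\hat w_i$ be the mean of the $w_{i'}$ over this set. Put
$\psi_i=w_i/\hat w_i$, or $\psi_i=1$ if $\hat w_i=0$. Then $\psi_i\leq I$.
Conditionally on the old variables the $\psi_i$ are independent, and by symmetry
they have mean $1$. So $\mu'=w\prod_i\psi_i\,\PP$ has the right marginal and the
right complexity.

By symmetry again, the conditional mean of $|\psi_i-w_i/\bar w|$ is equal to
that of $|1-\hat w_i/\bar w|$. This is at most $(n/I\bar w)^{1/2}$, because
$w_i$ has conditional variance at most $n\bar w$. Multiplying by $w$,
integrating and telescoping, we see that the two densities differ by at most
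$J(n/I)^{1/2}\leq\theta$ in $L^1(\PP)$.
\end{proof}

\subsection{The Markov property}
The next lemma says that whatever the atoms not contained in $\ell$ reveal about
$X_{\CA_\ell}$ can also be learned from atoms whose flats strictly contain
$\ell$.

\begin{lemma}
\label{lem:remove}
There is an elementary $E_0$ with the following property. For every scheme
$(\CA,\mu)$ of size $m$ and every flat $\ell$ of dimension $j<d$, there is an
extension $(\CB,\nu)$ of size $m^{E_0}$ such that
$$
H_\nu(X_{\CA_\ell}\mid X_{\CB_{>\ell}})\leq
H_\mu(X_{\CA_\ell}\mid X_{\CA_{\not\subset\ell}})+m_j^{-3}\ .
$$
\end{lemma}

\begin{proof}
Write $X=X_{\CA_\ell}$. We start from $\CC=\CA_{\not\subset\ell}$ and modify
$\CC$ and the measure step by step. No atom of $\CC$ will ever have its flat
contained in $\ell$. Call an atom of $\CC$ \emph{foreign} if its flat does not
contain $\ell$. The aim is to get rid of the foreign atoms. Note that they are
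not full.

\emph{One step.} Among the supports of foreign atoms, choose $S$ of smallest
dimension, and then of smallest cardinality. No atom of $\CC$ has a support
strictly contained in $S$, since such an atom would be foreign. Let $\CY$ be the
set of atoms of $\CC$ with support $S$, and put
$\CD=\CA_\ell\cup(\CC\setminus\CY)$.

Apply Lemma~\ref{lem:copies} to $S$, with parameters $J$ and $\theta$ to be
chosen. Put $Y=X_\CY$ and $Z_0=X_\CD$. Let $Z_1,\dots,Z_J$ be obtained from
$Z_0$ by substituting the $J$ copies for $y_{S,0}$. By~\eqref{eq:miss}, $Y$ does
not depend on $y_{S,0}$. So, under the exact law in Lemma~\ref{lem:copies}, the
law of $(Y,Z_0,\dots,Z_J)$ is invariant under permutations of the $Z_t$, and
$$
\sum_{t=0}^{J-1}I(Y;Z_0\mid Z_1,\dots,Z_t)
=H(Y)-H(Y\mid Z_1,\dots,Z_J)\leq|\CY|\ .
$$
Choose $t$ such that the corresponding term is at most $|\CY|/J$. Under the new
admissible measure it is at most $\epsilon'=|\CY|(1/J+O(\sqrt\theta))$. Let
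$\CC'$ consist of $\CC\setminus\CY$ and of the atoms occurring in
$Z_1,\dots,Z_t$. Since $Z_0=(X,X_{\CC\setminus\CY})$,
$$
H(X\mid X_{\CC'})\leq H(X\mid X_{\CC'},Y)+I(Y;Z_0\mid Z_1,\dots,Z_t)
\leq H(X\mid X_\CC)+\epsilon'\ .
$$
We replace $\CC$ by $\CC'$.

\emph{Termination.} A new atom has support $S'\cup S$, where $S'$ is the support
of an atom of $\CD$. If that atom is in $\CA_\ell$, the new one is not foreign.
Otherwise $S'\cup S$ strictly contains $S$. Hence the supports are treated in
order of increasing dimension, and none is treated twice. Every support that
occurs is a union of supports of atoms of $\CA$. If it has dimension $i$, it
therefore lies in $[-m_i,m_i]^d$. So there are at most $n_i=2^{(2m_i+1)^d}$
steps with $\dim S=i$. In such a step we choose $J$ and $1/\theta$, polynomial
in $|\CY|$, $n_i$ and $m_j$, so that $\epsilon'\leq m_j^{-3}/(dn_i)$.

At the end, let $\CB=\CA\cup\CC$ and let $\nu$ be the current measure. Then
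$\CC\subset\CB_{>\ell}$, the law of $X_\CA$ has not changed, and the inequality
of the lemma holds.

\emph{Size.} A step multiplies the number of atoms of dimension $\leq i$ in
$\CA_\ell\cup\CC$ by at most $J+1$. In a step with $\dim S=i$, the value of $J$
is polynomial in this number and in $n_i$ and $m_j$. By induction on $i$, the
product of the factors $J+1$ over all steps with $\dim S\leq i$ is elementary in
$m_{\max(i,j)}$.

The final set $\CC$ has only atoms of dimension $>j$. Let $j<i\leq d$. In a step
with $\dim S\geq i$, a new atom of dimension $\leq i$ has the same flat as $S$.
It is therefore foreign, and is removed later. So the atoms of dimension
$\leq i$ in the final set were present at the start or were created in steps
with $\dim S\leq i-1$. Their number is at most $m_i$ times an elementary
function of $m_{i-1}$.

Finally, the number of steps and all the values of $J$ and $1/\theta$ are
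elementary in $m_{d-1}$. By Lemma~\ref{lem:copies}, the complexity of $\nu$ and
the indices are at most a power of $m_{d+1}$, with an exponent elementary in
$m_{d-1}$.
\end{proof}

Combining this with~\eqref{eq:stable}, we get:

\begin{corollary}
\label{cor:markov}
If $(\CA,\mu)$ is $E_0$-stable of size $m$ then, for every flat $\ell$ of
dimension $j<d$,
$$
I_\mu\bigl(X_{\CA_\ell};X_{\CA_{\not\subset\ell}}\mid X_{\CA_{>\ell}}\bigr)
\leq2m_j^{-3}\ .
$$
\end{corollary}

\section{Proof of Theorem~\ref{th:model}}
\label{sec:model}

\subsection{Matching a scheme with its translate}
Let $(\CA,\mu)$ be a scheme of size $m$, with $m_0\geq|e|$, and put
$n=m_{d+1}$ and $\theta=n^{-12}$. Let $\sigma$ be the displacement that
translates by $e$ and exchanges the indices $i$ and $i+n$ for $1\leq i\leq n$.
An atom of $\CA$ of positive dimension has a non-zero index. So $\CA$ and
$\sigma\CA$ have only atoms of dimension $0$ in common.

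\begin{lemma}
\label{lem:match}
There is an elementary $E_1$, independent of $(\CA,\mu)$, for which the
following holds. There exists an $E_0$-stable scheme $(\CB,\nu)$, of a size $m'$
with $m\leq m'$ and $2m'\leq m^{E_1}$, such that:
\begin{enumerate}
\item $\CA\cup\sigma\CA\subset\CB$;
\item the laws of $X_\CA$ and of $X_{\sigma\CA}$ under $\nu$ are within
$\theta/2$ of the law of $X_\CA$ under $\mu$;
\item with $\nu$-probability at least $1-\theta$, we have
$X_{\sigma\alpha}=X_\alpha$ for all full atoms $\alpha\in\CA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mu=w\PP$, and let $O$ be the vector of the $X_\alpha$ with
$\alpha\in\CA$ full. Let $w^\sigma$ and $O^\sigma$ be the same functions of the
displaced atoms. Write $\mu(z)=\mu(O=z)$, and call $z$ \emph{good} if
$\mu(z)\geq\theta2^{-m_d}/10$. The other values have total mass at most
$\theta/10$. Define
$$
w^*=\sum_{z\text{ good}}\frac1{\mu(z)}\,w\one_{\{O=z\}}\cdot
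w^\sigma\one_{\{O^\sigma=z\}}\ .
$$
By parts (b) and (c) of Proposition~\ref{prop:local}, both
$\E_0(w\one_{\{O=z\}})$ and $\E_0(w^\sigma\one_{\{O^\sigma=z\}})$ are within
$2n4^n\eta$ of the constant $\mu(z)$ in $L^1(\PP)$.

The original and the displaced atoms use disjoint sets of non-zero indices, so
they are independent given $x$ and $y_{Q,0}$. Integrating out the variables with
indices greater than $n$ therefore turns $w^*$ into
$w\one_{\{O\text{ good}\}}$, up to an error $e^{O(n)}\eta$ in $L^1$. In the same
way, integrating out the variables with indices in $[n]$ gives
$w^\sigma\one_{\{O^\sigma\text{ good}\}}$, up to the same error. As
$\eta=2^{-R^2}$, these errors are negligible compared with $\theta$.

Let $\mu^*$ be the normalization of $w^*\PP$. Using (b) once more, we see that
it satisfies (2) with $\theta/4$ in place of $\theta/2$, and that $O=O^\sigma$
almost surely. The scheme $(\CA\cup\sigma\CA,\mu^*)$ has size
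$(2m_0,\dots,2m_d,n^{O(m_d)})$, where we take the last coordinate to be at least
$n^2$. We conclude by applying Lemma~\ref{lem:stable} to this scheme, with
$E=E_0$.
\end{proof}

\subsection{Choice of the scheme}
Let $A$ be as in Theorem~\ref{th:model}. Choose $m_0$, elementary in
$k,L,1/\delta,1/\epsilon$, larger than $|P|$, $|e|$ and the coordinates of the
points of $P$, and so large that $\epsilon_1=m_0^{-1/2}$ is much smaller than
$\delta$ and $\epsilon/(L|V|)$. Implied constants in the rest of this section
depend only on $d$.

We start from the scheme $(P,\PP)$, of size $(m_0,\dots,m_0)$.
Lemma~\ref{lem:stable} gives an $E_1$-stable scheme $(\CA,\mu)$ with
$P\subset\CA$. Let $m$ be its size, and let $\sigma$ and $(\CB,\nu)$ be as in
Lemma~\ref{lem:match}. All the sizes involved, including those of the extensions
in the definition of stability, are elementary in $m_0$. So $R$, and hence the
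lower bound on $N$, can be taken elementary.

For each proper flat $\ell$, let $\lambda_\ell(\,\cdot\,)$ be the conditional
law of $X_{\CA_\ell}$ given $X_{\CA_{>\ell}}$ under $\mu$. It is chosen
arbitrarily on values of probability zero. List the flats of $\CB$ in order of
decreasing dimension, and let $X_{\prec\ell}$ denote the variables on the flats
listed before $\ell$. We claim that
\begin{gather}
\label{eq:A}
\sum_\ell\E_\nu\bigl\Vert\law_\nu(X_{\CB_\ell}\mid X_{\prec\ell})
-\law_\nu(X_{\CB_\ell}\mid X_{\CB_{>\ell}})\bigr\Vert=O(\epsilon_1)\ ,\\
\label{eq:B}
\sum_\ell\E_\nu\bigl\Vert\law_\nu(X_{\CA_\ell}\mid X_{\CB_{>\ell}})
-\lambda_\ell(X_{\CA_{>\ell}})\bigr\Vert=O(\epsilon_1)\ ,\\
\label{eq:C}
\sum_\ell\E_\nu\bigl\Vert\law_\nu(X_{\sigma(\CA_\ell)}\mid X_{\CB_{>\ell+e}})
-\lambda_\ell(X_{\sigma(\CA_{>\ell})})\bigr\Vert=O(\epsilon_1)\ ,
\end{gather}
where the sums are over proper flats.

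A flat listed before $\ell$ is not contained in $\ell$, and $\CB$ has at most
$m'_j$ flats of dimension $j$. So~\eqref{eq:A} follows from
Corollary~\ref{cor:markov} and Pinsker's inequality.

The scheme $(\CB,\nu)$ is an extension of $(\CA,\mu)$ of size $m^{E_1}$. By
stability and continuity of entropy,
$I_\nu(X_{\CA_\ell};X_{\CB_{>\ell}}\mid X_{\CA_{>\ell}})\leq2m_j^{-3}$ for
$\dim\ell=j$. This gives~\eqref{eq:B}, since $\CA$ has at most $m_j$ flats of
dimension $j$.

Finally, apply $\sigma\inv$ to the atoms of $\CB$ and to those on which the
density of $\nu$ depends, and renormalize. By Proposition~\ref{prop:local}(b),
this changes the joint law of the variables by $O(R\eta)$. By
Lemma~\ref{lem:match}(2), the resulting scheme is again an extension of
$(\CA,\mu)$ of size $m^{E_1}$. The same argument gives~\eqref{eq:C}.

For $p\in P$, let $F_p(X_\CA)\in[0,1]$ be the mass that
$\lambda_{\{p\}}(X_{\CA_{>\{p\}}})$ gives to the value $1$. It depends only on
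the atoms whose flats strictly contain $\{p\}$. We have
\begin{gather}
\label{eq:F1}
\E_\nu F_p(X_\CA)\geq\delta/3-O(\epsilon_1)\quad\text{for }p\in P\ ,\\
\label{eq:F2}
\E_\nu\bigl|F_p(X_\CA)-F_{p-e}(X_{\sigma\CA})\bigr|=O(\epsilon_1)
\quad\text{for }p\in P\cap(P+e)\ ,\\
\label{eq:F3}
\E_\nu\prod_{p\in V'}F_p(X_\CA)=O(\epsilon_1)
\quad\text{for every copy }V'\subset P\text{ of }V\ .
\end{gather}
Indeed, \eqref{eq:F1} comes from Proposition~\ref{prop:local}(a).
By~\eqref{eq:B} and~\eqref{eq:C}, both functions in~\eqref{eq:F2} are close to
$\nu(X_p=1\mid X_{\CB_{>\{p\}}})$. By~\eqref{eq:A} and~\eqref{eq:B}, the left
side of~\eqref{eq:F3} is within $O(\epsilon_1)$ of
$\E_\nu\prod_{p\in V'}X_p$. This product is identically zero, because
$X_p=f(x'+hp)$ and $A$ contains no copy of $V$.

\subsection{An exact model}
From now on we use only the atoms of $\CB$ of positive dimension. We define a
random family $Z=(Z_\alpha)$ indexed by them, flat by flat, in order of
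decreasing dimension.

For the full atoms, we draw $z$ with the law given by $\nu$, and then overwrite
$z_{\sigma\alpha}$ with $z_\alpha$ for every full $\alpha\in\CA$.

For a proper flat $\ell$, we draw $Z_{\CB_\ell}$ from
$\law_\nu(X_{\CB_\ell}\mid X_{\CB_{>\ell}})$, evaluated at $Z_{\CB_{>\ell}}$. We
then correct its coordinates in the two disjoint sets $\CA_\ell$ and
$\sigma(\CA_{\ell-e})$, by optimal couplings, so that their conditional laws
become exactly
\begin{equation}
\label{eq:marginals}
\lambda_\ell(Z_{\CA_{>\ell}})\quad\text{and}\quad
\lambda_{\ell-e}(Z_{\sigma(\CA_{>\ell-e})})\ .
\end{equation}
Write $\Lambda_\ell(Z_{\CB_{>\ell}})$ for the resulting conditional law of
$Z_{\CB_\ell}$.

We compare the law of $Z$ with the one given by $\nu$, one flat at a time. By
\eqref{eq:A}--\eqref{eq:C} and Lemma~\ref{lem:match}(3), they are within
$O(\epsilon_1)$. So \eqref{eq:F1}--\eqref{eq:F3} also hold for $Z$.

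\subsection{Gluing along $e$}
We now construct copies $Z^{(n)}$ of $Z$, for $n\in\Z$, such that
\begin{equation}
\label{eq:glue}
Z^{(n)}_{\sigma\alpha}=Z^{(n+1)}_\alpha\quad
\text{for all $n$ and all $\alpha\in\CA$ of positive dimension.}
\end{equation}
If an atom $\alpha$ has flat $\ell$, we place $Z^{(n)}_\alpha$ on the flat
$\ell+ne$. The two sides of~\eqref{eq:glue} are then on the same flat. The
\emph{label} of a flat $\ell$ is the collection of all the variables placed on
it:
$$
\zeta_\ell=\bigl(Z^{(n)}_{\CB_{\ell-ne}}\colon n\in\Z\bigr)\ .
$$

On the whole space we use the same vector $z$ for every $n$. This is compatible
with~\eqref{eq:glue}.

Let $\ell$ be a proper flat, and suppose that the labels of the larger flats
have been defined and satisfy~\eqref{eq:glue}. We want the $n$-th block of
$\zeta_\ell$ to have the conditional law
$\Lambda_{\ell-ne}(Z^{(n)}_{\CB_{>\ell-ne}})$. Blocks $n$ and $n+1$ have to
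share the coordinates identified in~\eqref{eq:glue}.
By~\eqref{eq:marginals}, both blocks prescribe the same law for these
coordinates, namely
$$
\lambda_{\ell-(n+1)e}\bigl(Z^{(n+1)}_{\CA_{>\ell-(n+1)e}}\bigr)\ .
$$
Moreover, the coordinates that a block shares with the preceding block are
disjoint from those that it shares with the following one. So the blocks can be
joined into a Markov chain indexed by $n\in\Z$. We draw $\zeta_\ell$ from the
law of this chain, independently for the different flats of a given dimension.

Each $Z^{(n)}$ has the law of $Z$. The conditional law of $\zeta_\ell$ depends
only on the labels of the flats strictly containing $\ell$. The rule that gives
it is invariant when the flats are translated by $e$ and $n$ is replaced by
$n+1$.

For $p\in\Z^d$ with $\bar p\in[L]^{d-1}$, define
$$
G_p=F_{\bar p}\bigl(Z^{(p_d)}_\CA\bigr)\ .
$$
This is a function of the labels of the flats through $p$, and $G_{p+e}$ is the
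same function of the labels of the translated flats. By~\eqref{eq:F2}
and~\eqref{eq:glue}, for $p\in P$ and $0\leq n<p_d$,
$$
\E\bigl|F_{p-ne}(Z_\CA^{(n)})-F_{p-(n+1)e}(Z_\CA^{(n+1)})\bigr|
=O(\epsilon_1)\ .
$$
Hence $\E|G_p-F_p(Z^{(0)}_\CA)|=O(L\epsilon_1)$. From~\eqref{eq:F1}
and~\eqref{eq:F3} we get
\begin{equation}
\label{eq:G}
\E G_p\geq\delta/4\quad\text{and}\quad\E\prod_{p\in V'}G_p\leq\epsilon
\end{equation}
for every $p\in P$ and every copy $V'\subset P$ of $V$.

\subsection{End of the proof}
It remains to express the labels by means of independent variables. For a proper
flat $\ell$ carrying a label, let $W(\ell)\in\CL$ be the span of the vectors of
$V-V$ that are parallel to $\ell$. It is a proper subspace, so
$e\notin W(\ell)$.

Consider the pairs $(\ell,c)$, where $c\subset\ell$ is a coset of $W(\ell)$
meeting $\Z^d$. The translations by multiples of $e$ act freely on these pairs,
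even when $\ell$ is parallel to $e$. In each orbit, choose a pair $(\ell,c)$ and
a \emph{sampler} for it. By this we mean a measurable function of a uniform
\emph{seed} in $[0,1]$ and of the labels of the larger flats, which produces
$\zeta_\ell$ with the right conditional law. We transport the sampler to the
other pairs of the orbit by translation.

For a proper $W\in\CL$, let $\Omega_W$ be a product of copies of $[0,1]$, one
for each orbit with $W(\ell)=W$. Let $\Omega_{\Q^d}$ be the probability space
carrying $z$.

Given $u\in\Omega$ and a point $p$, we compute labels for the flats $\ell$
through $p$, in order of decreasing dimension. For $\ell$ we use the sampler of
the pair $(\ell,p+W(\ell))$, and the seed that $u$ assigns to the orbit of this
pair. Let $\varphi(p,u)$ be the resulting value of $G_p$. By construction
$\varphi(p+e,u)=\varphi(p,u)$, so we can write
$\varphi(p,u)=\varphi_{\bar p}(u)$.

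Two distinct flats through $p$ give pairs in distinct orbits. Indeed, if one
pair is the translate of the other by $ne$, then $p+W=p+ne+W$, and so $n=0$.
Thus the flats through $p$ use independent seeds, and
$\int\varphi_{\bar p}=\E G_p\geq\delta/4$.

Finally, let $V'\subset P$ be a copy of $V$, and run this computation at each
$p\in V'$ with $u=u^p$. If $p,p'\in V'$ lie on a flat $\ell$, then $p-p'$ is a
multiple of a vector of $V-V$, so $p-p'\in W(\ell)$. The two points therefore
use the same sampler and the same seed for $\ell$. By downward induction on the
dimension, they obtain the same label. Distinct flats meeting $V'$ use
independent seeds, since they correspond either to different cosets or to the
same coset and different orbits. Hence
$(\varphi_{\bar p}(u^p)\colon p\in V')$ has the law of $(G_p\colon p\in V')$,
and we conclude by~\eqref{eq:G}.\qed

\section{Passing to a subgrid}
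\label{sec:local}

We now prove Proposition~\ref{prop:local}. We first find a subgrid on which all
correlations of bounded complexity have the same average along all
progressions. Then we show that this forces property (c).

\subsection{Stable correlations}
Given $f\colon\Z^d\to\{0,1\}$, a \emph{product of complexity $R_1$} is a
function on $\Z^d\times\Z^n$ of the form
$$
\Phi(x,h)=\prod_{i=1}^Kg_i(x+\Theta_ih)\ ,
$$
where $K,n\leq R_1$, each $g_i$ is $f$ or $1-f$, and the $\Theta_i$ are integer
matrices with entries at most $R_1$ in absolute value. The number of such
products is elementary in $R_1$.

\begin{lemma}
\label{lem:walsh}
Let $0<\kappa<1/2$ and $0<\rho<\delta/10$, and let $N_0$ exceed a suitable
elementary function of $R_1,1/\kappa,1/\rho,N_*$. If $A\subset[-N_0,N_0]^d$ has
density at least $\delta$, there exist $a$, $r$ and $N\geq N_*$ such that
$f(x)=\one_A(a+rx)$ has the following property. Put
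$H=\lceil N^{\kappa/2}\rceil$. For every product $\Phi$ of complexity $R_1$
there is $c(\Phi)\in[0,1]$ with
$$
\Bigl|\E_{u\in[\rho N]^d}\,\E_{v\in[H]^n}\Phi(x+u,h+sv)-c(\Phi)\Bigr|\leq\rho
$$
whenever $1\leq s\leq N/H^2$ and $|x|,|h|\leq N/(8R_1^2)$. Moreover
$c(f)\geq\delta/2$.
\end{lemma}

\begin{proof}
Put $H_j=\lceil N_j^{\kappa/2}\rceil$ and $N_{j+1}=\lceil N_j^{\kappa/4}\rceil$.
We consider random chains of grids $\Gamma_j=a_j+r_j[-N_j,N_j]^d$,
$0\leq j\leq J$, with $a_0=0$ and $r_0=1$. At stage $j$ an integer
$1\leq s_j\leq N_j/H_j^2$ is chosen, in any way depending on the past. Then
$r_{j+1}=r_js_j$, and $a_{j+1}$ is drawn uniformly in $\Gamma_j$.

We write $o(1)$ for a quantity bounded by $N_J^{-\kappa/4}$ times an elementary
function of $J,R_1,1/\rho$. A \emph{box} of $\Gamma_j$ is a subset of the form
$a_j+r_j(x+[\rho N_j]^d)$. Its relative measure is at least $\tau=(\rho/3)^d$.
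If $\Gamma'$ is $\Gamma_j$ or a box of $\Gamma_j$, and $g$ is bounded and known
at stage $j$, then
\begin{equation}
\label{eq:mart}
\E_{a_{j+1}}\one_{\Gamma'}(a_{j+1})\,\E_{\Gamma_{j+1}}g
=\E_{\Gamma_j}(\one_{\Gamma'}g)+o(1)\norm g_\infty\ .
\end{equation}

Fix $\Theta_1,\dots,\Theta_K$. For real functions $g_1,\dots,g_K$ on $\Z^d$ and
for $|x|,|h|\leq N_j/(8R_1^2)$, put
$$
C_j(x,h)=\E_{u\in[\rho N_j]^d}\,\E_{v\in[H_j]^n}\prod_{i=1}^K
g_i\bigl(a_j+r_j(x+u+\Theta_i(h+s_jv))\bigr)\ ,
$$
and let $\omega_j(g_1,\dots,g_K)=\max C_j-\min C_j$. Let $B=10/\tau$. We claim
that, if the $g_i$ are bounded by $1$ and known at stage $j_0$, then,
conditionally on the past,
\begin{equation}
\label{eq:claim}
\E\sum_{j_0\leq j<J}\omega_j(g_1,\dots,g_K)\leq U_K:=3BJ^{1-3^{-K}}\ .
\end{equation}

For $K=1$, put $\bar g_j=\E_{\Gamma_j}g_1$. By~\eqref{eq:mart} this is a
martingale up to $o(1)$, so
$\E\sum_j|\bar g_{j+1}-\bar g_j|\leq\sqrt J+o(1)$. Up to $o(1)$, $C_j(x,h)$ is
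the mean of $g_1$ on a box. By~\eqref{eq:mart} again, this mean differs from
$\bar g_j$ by at most $\tau\inv\E_{a_{j+1}}|\bar g_{j+1}-\bar g_j|+o(1)$. The
claim follows.

Let $K\geq2$ and $\varepsilon=BJ^{-3^{-K}}$. We may assume that
$\varepsilon<1$. We maintain a function $g$, initially equal to $g_K$. Call
stage $j$ \emph{active} if $|C_j(x,h)|>\varepsilon$ for some $(x,h)$, where
$C_j$ is computed for $g_1,\dots,g_{K-1},g$. In this case $C_j(x,h)$ is, up to
$o(1)$, the mean of $gg^*$ on a box $\Gamma'$, where
$$
g^*(y)=\E_{v\in[H_j]^n}\prod_{i<K}
g_i\bigl(y+r_j(\Theta_i-\Theta_K)(h+s_jv)\bigr)\ .
$$
If $a_{j+1}\in\Gamma'$, we subtract $\pm(\varepsilon/2)g^*$ from $g$, with the
sign of $C_j(x,h)$. By~\eqref{eq:mart}, an active stage decreases the expected
value of $\E_{\Gamma_j}g^2$ by at least $\tau\varepsilon^2/2$, and the other
stages change it by $o(1)$. So the expected number of active stages is at most
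$3/(\tau\varepsilon^2)$.

At any stage $j'>j$, the function $g^*$ is evaluated at points $y+\Theta_Kh'$,
where $h'\in r_{j+1}[-N_{j+1},N_{j+1}]^n$ and the other functions are evaluated
at $y+\Theta_ih'$. Since $N_{j+1}/H_j=o(1)$, we can replace $v$ by
$v+h'/r_{j+1}$ in the definition of $g^*$. This gives
$$
g^*(y+\Theta_Kh')=\E_v\prod_{i<K}g_i(y+\Theta_ih'+b_{i,v})+o(1)\ ,
$$
where $b_{i,v}=r_j(\Theta_i-\Theta_K)(h+s_jv)$ does not depend on $j'$, $y$ or
$h'$. Therefore
$$
\omega_{j'}(g_1,\dots,g_{K-1},g^*)\leq
\E_v\,\omega_{j'}\bigl(g_i\cdot g_i(\,\cdot+b_{i,v})\colon i<K\bigr)+o(1)\ .
$$
By the induction hypothesis, the expected sum of these quantities over $j'>j$ is
at most $U_{K-1}+o(1)$.

An active stage contributes at most $2$ to the sum in~\eqref{eq:claim}. At any
other stage, $g$ contributes at most $2\varepsilon$, and $g_K-g$ is the sum of
the functions subtracted earlier. So the left side of~\eqref{eq:claim} is at
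most
$$
2\varepsilon J+\frac3{\tau\varepsilon^2}(2+U_{K-1})+o(1)
\leq2\varepsilon J+B\varepsilon^{-2}U_{K-1}\leq U_K\ .
$$
The claim is proved.

Now use the functions $\one_A$ and $1-\one_A$. At each stage, choose $s_j$ so as
to maximize the sum of the $\omega_j$ over all products of complexity $R_1$.
By~\eqref{eq:claim}, for some $J$ elementary in $R_1,1/\rho$ there is a stage
$j\geq1$ at which this maximum has expectation at most $\rho\delta/20$. The mean
of $\one_A$ on the box $a_j+r_j[\rho N_j]^d$ has expectation at least
$\delta-o(1)$, so it is at least $3\delta/4$ with probability at least
$\delta/5$. Hence, for some outcome, this mean is at least $3\delta/4$ and the
maximum is at most $\rho/2$.

We take $(a,r,N)=(a_j,r_j,N_j)$. The average of $C_j(x,h)$ over all allowed
$(x,h)$ does not depend on $s_j$, up to $o(1)$, and we take $c(\Phi)$ to be its
value for $s_j=1$. Since $N_J\geq N_0^{(\kappa/4)^J}$, an elementary lower bound
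on $N_0$ makes all the terms $o(1)$ small enough and gives $N\geq N_*$.
\end{proof}

We use the lemma in the following way. Put $M=\lfloor\sqrt\rho\,N\rfloor$ and
$M_1=\lfloor\sqrt N\rfloor$. From now on, implied constants are elementary in
$R_1$, the number $\rho$ is small in terms of them, and $N$ is large in terms of
$1/\rho$ and $1/\kappa$. Call a random vector $(x,h)$ \emph{smooth} if it is
$O(M)$ and if, for some $s\leq N/H^2$, its law changes by $O(\sqrt\rho)$ under
every translation by an element of $[\rho N]^d\times s[H]^n$. Then
\begin{equation}
\label{eq:smooth}
\E\,\Phi(x,h)=c(\Phi)+O(\sqrt\rho)\quad\text{for every smooth }(x,h)\ .
\end{equation}
The random vectors used below are affine images of uniform points in boxes. In
each case, smoothness is checked by translating the uniform point.

\subsection{A theorem of Gowers}
\label{subsec:gowers}
Let $N'$ be a prime, $B\subset\Z_{N'}^n$ and $\phi\colon B\to\Z_{N'}$.
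Following~\cite[Section~14]{G1}, we say that $\phi$ has the \emph{product
property with parameter $\gamma$} if the following holds. Let
$\psi_1,\dots,\psi_p$ be restrictions of $\phi$ to lines parallel to the same
coordinate axis, viewed as functions of that coordinate. Let $\theta\geq0$ be a
function supported on the intersection of their domains. Then
\begin{equation}
\label{eq:product}
\sum\theta(a)\theta(b)\theta(c)\theta(d)\geq
\frac{\gamma^{8p}}{N'}\Bigl(\sum_a\theta(a)\Bigr)^4\ ,
\end{equation}
where the first sum is over the quadruples with $a+b=c+d$ and
$\psi_i(a)+\psi_i(b)=\psi_i(c)+\psi_i(d)$ for every $i$.

\begin{theorem*}[Gowers]
For every $K_0$ there is $\kappa\in(0,1/2)$, with $1/\kappa$ elementary in
$K_0$, such that the following holds when $N'$ exceeds an elementary function of
$K_0$. Let $n\leq K_0$ and $|B|\geq N'^{\,n}/K_0$, and let
$\phi\colon B\to\Z_{N'}$ have the product property with parameter $1/K_0$. Put
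$T=\lceil N'^{\,\kappa}\rceil$. Then there exist a cube $b+s[T]^n$, with
$1\leq s\leq N'^{\,1-2\kappa}$, and a multi-affine function
$\phi_0\colon\Z_{N'}^n\to\Z_{N'}$ such that:
\begin{enumerate}
\item $\phi$ is defined and equal to $\phi_0$ on a proportion at least $\kappa$
of the cube;
\item the values of $\phi_0/N'$ on the cube are within $T^{-2}$ of one another
modulo $1$.
\end{enumerate}
\end{theorem*}

This is Theorem~16.2 of~\cite{G1}, used as in the proof of Corollary~16.11
there, followed by the partition Lemma~5.10 of the same paper. These results,
whose constants are explicit, give (1) and (2) on a product of progressions
modulo $N'$ that have the same difference and have length a power of $N'$. To
obtain a cube as above, use Dirichlet's theorem to replace the difference by a
multiple that is small modulo $N'$. Then cut the product into cubes, keep one of
them by the pigeonhole principle, and decrease $\kappa$.

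\subsection{Degree lowering}
Let $\CA$ be a set of $K\leq R$ full atoms, and fix a value of $X_\CA$.
By~\eqref{eq:coord}, the indicator of this value is $\Phi(x',h,t)$ for a product
$\Phi$, where $t=(t_{q,i}\colon q\in Q,\ 1\leq i\leq R)$ ranges over some
$\Z^n$. For $z=(x,h)\in\Z^{d+1}$, define
$$
D(z)=\E_{t\in[M]^n}\Phi(z,t)-c(\Phi)\in[-1,1]\ .
$$
For $\bt=(\bt_1,\dots,\bt_j)\in(\Z^{d+1})^j$, put
$$
D_\bt(z)=\prod_{\omega\in\{0,1\}^j}D(z+\omega\cdot\bt)\ .
$$
We choose $R_1$, elementary in $R$, so large that every product arising when
$D_\bt$ is expanded, for $j\leq R$, has complexity $R_1$.
By~\eqref{eq:smooth}, there are numbers $c_j$ such that
\begin{equation}
\label{eq:cj}
\E\,D_\bt(z)=c_j+O(\sqrt\rho)\quad\text{for every smooth }(z,\bt)\ .
\end{equation}
They play the role of the powers of the box seminorms of $D$. Let
$Z=[2M]^{d+1}$. We have $\E_ZD=O(\sqrt\rho)$ by~\eqref{eq:smooth}, and
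$c_1=(\E_ZD)^2+O(\sqrt\rho)=O(\sqrt\rho)$.

\begin{lemma}
\label{lem:lower}
Given $\gamma_0>0$, one can choose $\kappa$ and then $\rho$, with $1/\kappa$ and
$1/\rho$ elementary in $R,1/\gamma_0$, so that $c_j\leq\gamma_0$ for
$1\leq j\leq R$.
\end{lemma}

\begin{proof}
Let $0\leq j\leq R-2$ and $0<\gamma<1$, and put $\gamma_1=2^{-d-3}\gamma$. We
show that
\begin{equation}
\label{eq:lower}
c_{j+1}\leq\gamma\gamma_1^2/100\quad\text{implies}\quad c_{j+2}\leq\gamma\ ,
\end{equation}
provided that $\kappa$ is given by Gowers' theorem for a large enough $K_0$,
elementary in $R,1/\gamma$, and that $\rho$ is small in terms of
$R_1,\gamma,\kappa$. The loss in~\eqref{eq:lower} is polynomial, so it can be
iterated $R$ times with a single $K_0$. As $c_1=O(\sqrt\rho)$, the lemma
follows.

Suppose that~\eqref{eq:lower} fails. Let $N'$ be a prime between $(j+3)M$ and
$2(j+3)M$, and write $\chi(a)=\exp(2\pi ia/N')$.

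\emph{Large Fourier coefficients.} Let $\bt$ be uniform in $[M]^{(d+1)j}$, and
let $z_1,\dots,z_4$ be uniform in $[M]^{d+1}$. By~\eqref{eq:cj},
$$
\E\,D_\bt(z_1+z_3)D_\bt(z_1+z_4)D_\bt(z_2+z_3)D_\bt(z_2+z_4)
\geq\gamma-O(\sqrt\rho)\ .
$$
For fixed $\bt$, this average is at most the square of the operator norm of the
kernel $D_\bt(z_1+z_3)$. This norm is at most
$2^{d+1}\max_\xi|\E_{z\in Z}D_\bt(z)\chi(\xi\cdot z)|$. Also
$\E_\bt(\E_ZD_\bt)^2=c_{j+1}+O(\sqrt\rho)$. Hence there are a set
$B\subset[M]^{(d+1)j}$, of density at least $\gamma/4$, and a map
$\xi\colon B\to\Z_{N'}^{d+1}$ such that, for $\bt\in B$,
\begin{equation}
\label{eq:fourier}
\bigl|\E_{z\in Z}D_\bt(z)\chi(\xi(\bt)\cdot z)\bigr|\geq\gamma_1
\quad\text{and}\quad|\E_ZD_\bt|\leq\gamma_1/2\ .
\end{equation}

\emph{The product property.} Define $\phi(\bt,u)=u\cdot\xi(\bt)$ on
$B\times\Z_{N'}^{d+1}$. It is affine in each coordinate of $u$,
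so~\eqref{eq:product} holds in these directions by the Cauchy--Schwarz
inequality.

For the other directions we repeat the argument of~\cite[Sections~12
and~14]{G1}. Extend $D$ periodically from $[N']^{d+1}$. On a line in the
direction of one coordinate $a$ of $\bt$, we can write
$\one_Z(z)D_\bt(z)=G(z)G'(z+av)$, where $|G|,|G'|\leq1$ and $v$ is a basis
vector. Given $p$ parallel lines, we take tensor products. We obtain functions
$G,G'$ on $\Z_{N'}^{(d+1)p}$, bounded by $1$, and a vector $v$ such that, on the
support of $\theta$,
$$
\bigl|\E_zG(z)G'(z+av)\chi(\Xi(a)\cdot z)\bigr|\geq\gamma_2^p,
\qquad\gamma_2=\gamma_1(2M/N')^{d+1}\ .
$$
Here $\Xi(a)$ lists the values of $\xi$ on the $p$ lines. Square, multiply by
$\theta(a)$ and sum. This gives
$$
\gamma_2^{2p}\sum_a\theta(a)\leq\E_w\sum_a\theta(a)\chi(\Xi(a)\cdot w)\,C_w(a)\ ,
$$
where $C_w(a)=\E_zG(z)G(z+w)G'(z+av)G'(z+w+av)$. The Fourier coefficients of
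$C_w$ have $\ell^1$ norm at most $1$. So the right side is at most
$$
\Bigl(\E_w\sum_{b\in\Z_{N'}}\Bigl|\sum_a\theta(a)\chi(\Xi(a)\cdot w+ab)\Bigr|^4
\Bigr)^{1/4}\ .
$$
The expression in parentheses is $N'$ times the $\theta$-weighted number of
additive quadruples that are also additive for $\Xi$. These quadruples are
additive for the restrictions of $\phi$. So $\phi$ has the product property with
parameter $\gamma_2$.

\emph{Conclusion.} Gowers' theorem gives $\phi_0$ and a cube
$\mathbf T\times\mathbf U$ of step $s$ and side $T$. Here $s\leq N/H^2$, and $T$
is much larger than $H$. As $sT$ is much smaller than $M$, we may assume, after
translating by multiples of $N'$, that the points of $\mathbf T$ congruent to a
point of $B$ belong to $B$.

For a proportion at least $\kappa/2$ of the $\bt\in\mathbf T$, we have
$\bt\in B$, and the multi-affine functions $u\cdot\xi(\bt)$ and $\phi_0(\bt,u)$
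agree on a proportion at least $\kappa/2$ of $\mathbf U$. A non-zero
multi-affine function vanishes on a proportion at most $(d+1)/T$ of
$\mathbf U$, so the two functions are equal. By (2), each coordinate of
$s\xi(\bt)/N'$ is then within $T^{-2}$ of an integer. Thus
$\chi(\xi(\bt)\cdot z)$ is almost invariant under translations by
$s[T]^{d+1}$, and~\eqref{eq:fourier} gives
$$
\E_{z\in Z}\bigl|\E_{u\in[T]^{d+1}}D_\bt(z+su)-\E_ZD_\bt\bigr|\geq\gamma_1/4\ .
$$
Therefore
$$
\E_{\bt\in\mathbf T}\,\E_{z\in Z}
\bigl(\E_{u\in[T]^{d+1}}D_\bt(z+su)-\E_ZD_\bt\bigr)^2
\geq\kappa\gamma_1^2/32\ .
$$
Expand the square. Each of the four terms is, up to sign, an average of the
form~\eqref{eq:cj} of order $j+1$, for a law that is smooth with step $s$. So
the left side is $c_{j+1}-2c_{j+1}+c_{j+1}+O(\sqrt\rho)=O(\sqrt\rho)$. This is a
contradiction when $\rho$ is small.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
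Put $\gamma_0=(\eta/10)^{2^{R+1}}$. Choose $\kappa$ and $\rho$ as in
Lemma~\ref{lem:lower}, with $\rho$ also small in terms of $\gamma_0$ and
$\delta$. Then apply Lemma~\ref{lem:walsh}. All the parameters are elementary in
$R,1/\delta,1/\eta$.

Under $\PP$, the vector $(x',h,t)$ of~\eqref{eq:coord} is smooth, with $s=1$.
So (a) follows from $c(f)\geq\delta/2$.

For (b), extend the translation of the supports to a permutation of $Q$, and
permute the variables $y_{q,i}$ accordingly. This preserves their law and the
value of $h$. By~\eqref{eq:coord}, the only remaining effect of the displacement
is to translate $x'$ by $O(M_1)$. Conditionally on the $y_{q,i}$, the variable
$x'$ is uniform in a cube of side $M$. So the law changes by $O(M_1/M)$.

For (c), we keep the notation $\Phi$, $D$, and first show that $\E_ZD^2$ is
small. We have
$$
\E_ZD^2=\E_{z\in Z}\,\E_{t\in[M]^n}D(z)\Phi(z,t)+O(\sqrt\rho)\ .
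$$
The $i$-th factor of $\Phi$ is a function of $x+hp_i+\Theta_i't$, and
$\Theta_i'$ has rank $d$ because the atom is full. Hence there are an integer
$s\geq1$ and integer matrices $\Psi_i$, all $O(1)$, such that the $i$-th factor
is unchanged when $(z,t)$ is translated by $(su,\Psi_iu)$, for any
$u\in\Z^{d+1}$.

Translate $(z,t)$ by $\sum_{i=1}^K(su_i,\Psi_iu_i)$ and average over
$u_1,\dots,u_K\in[M_1]^{d+1}$. This changes the average by $O(M_1/M)$, and the
$i$-th factor does not depend on $u_i$. We apply the Cauchy--Schwarz inequality
once in each $u_i$. The $2^K$-th power of the new average is bounded by
$$
\E_{z\in Z}\,\E_{u^0,u^1}\prod_{\omega\in\{0,1\}^K}
D\Bigl(z+s\sum_iu_i^{\omega_i}\Bigr)=c_K+O(\sqrt\rho)\leq2\gamma_0\ .
$$
Thus $\E_ZD^2\leq\eta^2/10$.

Finally, let $\beta=\E_0\Phi(x',h,t)$, and consider the product
$$
\Phi_2(x,h,t,t')=\Phi(x,h,t)\,\Phi(x,h,t')\ .
$$
We have $\E\beta=c(\Phi)+O(\sqrt\rho)$. Taking two independent copies of the
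variables $y_{q,i}$, $i\geq1$, expresses $\E\beta^2$ as the average of $\Phi_2$
for a smooth law. The quantity $\E_Z(D+c(\Phi))^2$ is the average of $\Phi_2$
for another smooth law. By~\eqref{eq:smooth},
$$
\E\beta^2=\E_Z\bigl(D+c(\Phi)\bigr)^2+O(\sqrt\rho)
=c(\Phi)^2+\E_ZD^2+O(\sqrt\rho)\ .
$$
So the variance of $\beta$ is at most $\eta^2$, and (c) follows.\qed

\end{document}
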